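\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\fb}{\mathfrak b}
\newcommand{\NN}{\mathscr N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

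\begin{document}
\title[Neumann and Wentzell problems of arbitrary order]{The Neumann problem and Wentzell boundary conditions for elliptic systems of arbitrary order on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain, and let $B$ be the system of order $2m$ defined by a non-negative coercive form with constant coefficients. We solve the Neumann problem for $B$ with data in $L^p$ and a non-tangential estimate for $\nabla^mu$, for all $p>1$ with $\frac{2(d-1)}{d+1}-\eps<p<2+\eps$. Beyond second order, such a result was known for the Bi-Laplacian. We also show that the domain of the weak co-normal trace is exactly $\{u\in H^{m+1/2}(\Omega)\mid Bu\in L^2(\Omega)\}$, and we use this to identify the domain of $B$ under Wentzell boundary conditions. The proof does not rely on coercivity of the form on the boundary, which is false in this generality.
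\end{abstract}
\maketitle

\section{Introduction}

Wentzell, or dynamic, boundary conditions describe a body whose boundary carries mass or energy of its own (cf.\ \cite{Gol06}). On a domain $\Omega$ with Lipschitz boundary $\Gamma$, form methods produce an analytic semigroup for such a problem with little effort \cite{AMPR03}. The hard part is to identify the domain of the generator, and this is a question about the Neumann problem with square integrable data.

For the fourth-order operators studied by Denk, Kunze and Plo\ss{} \cite{DKP21} and by Plo\ss{} \cite{Plo24}, the problem splits into two problems of second order, to which the $H^{3/2}$-theory of \cite{JK81,BGM22} applies. In \cite[Section~5]{Plo24}, higher powers of the Neumann Laplacian are considered, and the abstract Neumann trace is identified on a part of its domain. No splitting of this kind is available for a free anisotropic plate, for strain gradient elasticity, or for the natural boundary conditions of $\int_\Omega|\nabla^mu|^2$. These examples call for a theory of the higher-order Neumann problem on Lipschitz domains. The aim of this article is to provide it.

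We consider forms
\[
\fb(u,v)=\int_\Omega Pu\cdot Pv\,dx,\qquad P=\sum_{|\alpha|=m}P_\alpha\partial^\alpha ,
\]
with constant matrices $P_\alpha$. Our only assumption is the algebraic condition which characterizes coercivity on $H^m(\Omega)$ (Hypothesis~\ref{hyp}). Put $B=P^*P$ and $\Tr v=(v,\nabla v,\dots,\nabla^{m-1}v)|_\Gamma$, and write $w^*$ for the non-tangential maximal function of $w$. Given an array $g\in L^p(\Gamma)$, the Neumann problem reads
\begin{alignat}{2}
Bu&=0&&\text{in }\Omega,\label{N1}\\
\fb(u,v)&=\la g,\Tr v\ra_\Gamma\quad&&\text{for all }v\in C_c^\infty(\R^d),\label{N2}\\
(\nabla^mu)^*&\in L^p(\Gamma).\label{N3}
\end{alignat}
This is the formulation of Verchota \cite{Ver05}, see also \cite{MM13}. For a plate, \eqref{N2} prescribes the bending moment in $L^p(\Gamma)$ and the Kirchhoff shear force in $W^{-1,p}(\Gamma)$.

For the Laplacian, the problem was solved by Jerison and Kenig \cite{JK81} for $p=2$ and by Dahlberg and Kenig \cite{DK87} in the optimal range $1<p<2+\eps$. The Lam\'e system was treated in \cite{DKV88}. For operators of arbitrary order, Pipher and Verchota \cite{PV95} settled the Dirichlet and regularity problems for $p$ near $2$; see \cite{Ver96} for systems and \cite{AMMM26} for recent work on the polylaplacian. The Neumann problem has lagged behind. Verchota \cite{Ver05} solved it for the Bi-Laplacian and $p$ near $2$, and Shen \cite{She07} lowered the exponent to $\frac{2(d-1)}{d+1}-\eps$. For general operators there are results in fractional spaces which exclude the endpoint $H^{m+1/2}$ (cf.\ \cite{Agr07,MM13}). Barton, Hofmann and Mayboroda \cite{BHM18} obtained an $L^2$-theory in the half-space, with rough coefficients. It does not transfer to Lipschitz domains, because flattening a Lipschitz boundary does not preserve $H^m$ for $m\ge2$. We refer to \cite{BM16} for a survey. To our knowledge, the solvability of \eqref{N1}--\eqref{N3} on general Lipschitz domains has not been established before, even for $\Delta^3$ and $p=2$.

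Our main results are as follows. For every coercive form $\fb$ as above, \eqref{N1}--\eqref{N3} is well posed modulo $\ker P$ whenever
\begin{equation}\label{range}
p>1\quad\text{and}\quad \frac{2(d-1)}{d+1}-\eps<p<2+\eps
\end{equation}
(Theorem~\ref{thm:Lp}). Moreover, a function $u\in H^m(\Omega)$ with $Bu\in L^2(\Omega)$ has square integrable Neumann data if and only if $u\in H^{m+1/2}(\Omega)$ (Theorem~\ref{thm:L2} and Corollary~\ref{cor:trace}).

The obstacle is that Rellich's identity controls only $Pu$ on $\Gamma$. If $|Pu|$ dominates $|\nabla^mu|$ pointwise, this suffices. Otherwise the classical method needs a boundary coercive estimate, which bounds $\nabla^mu$ by $Pu$ in $L^2(\Gamma)$ for solutions; see \cite{DKV88} and the discussion in \cite{Ver10}. For general coercive forms this estimate fails, even on a square (Remark~\ref{rem:square}). We show instead that smallness of the Neumann data passes from $u$ to each conjugate solution $\partial_j\partial_d^{-1}u$, provided that the data are tested only against derivatives of conjugate solutions. By induction, $P$ applied to any iterated conjugate is small on $\Gamma$, and the Nullstellensatz recovers $\nabla^mu$ from finitely many of these. The conjugate solutions, and the idea of iterating boundary estimates along them, come from the treatment of the Dirichlet problem in \cite{PV95}. The use of the Nullstellensatz goes back to the interior theory of Aronszajn and Smith \cite{Smi70}.

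In Section~\ref{sec:setting} we fix the setting and recall the tools from harmonic analysis. Section~\ref{sec:L2} contains the central estimate and the $L^2$-theory. In Section~\ref{sec:Lp} we pass to the range \eqref{range} by the real-variable method of \cite{She07}. In Section~\ref{sec:W} we return to Wentzell boundary conditions.

\section{The setting}\label{sec:setting}

Throughout, $\Omega\subset\R^d$, $d\ge2$, is a bounded connected Lipschitz domain with boundary $\Gamma$ and outer normal $\nu$, and $\rho(x)=\dist(x,\Gamma)$. Functions take values in real vector spaces, which we suppress from the notation, and $\nabla^ku$ is the symmetric tensor of all derivatives of order $k$. We write $\la\cdot,\cdot\ra_\Omega$, $\la\cdot,\cdot\ra_\Gamma$, $\|\cdot\|_\Omega$, $\|\cdot\|_\Gamma$ for the $L^2$-pairings and norms, and $\|\cdot\|_{\Gamma,p}$ for the norm of $L^p(\Gamma)$. The space $H^{1-m}(\Omega)$ is the dual of $H_0^{m-1}(\Omega)$, and fractional spaces carry the Gagliardo norm.

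In Sections~\ref{sec:setting} and~\ref{sec:L2}, the constants hidden in $\lesssim$ and $\approx$ may depend on $P$ and on the exponents, multi-indices and cut-off functions involved. They depend on $\Omega$ only through its Lipschitz character, that is, the number, size and Lipschitz constants of the coordinate cylinders.

\subsection{The form}

\begin{hyp}\label{hyp}
Let $m,n,l\in\N$ and $P=\sum_{|\alpha|=m}P_\alpha\partial^\alpha$ with $P_\alpha\in\R^{l\times n}$. The matrix $P(\zeta)=\sum_\alpha P_\alpha\zeta^\alpha$ is injective on $\C^n$ for every $\zeta\in\C^d\setminus\{0\}$.
\end{hyp}

We assume this from now on, and we set $\fb(u,v)=\la Pu,Pv\ra_\Omega$ and $B=(-1)^m\sum_\alpha P_\alpha^T\partial^\alpha P$. The system $B$ is real and symmetric, and it satisfies the Legendre--Hadamard condition. The following facts are classical \cite{Nec66,Smi70}.

\begin{lemma}\label{lem:AS}\leavevmode
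\begin{enumerate}[\upshape(i)]
\item There is $k_0\in\N$ such that $\nabla^{m+k_0}u$ is a fixed linear function of $\nabla^{k_0}Pu$. In particular, $\ker P$ is a finite-dimensional space of polynomials.
\item We have $\|u\|_{H^m(\Omega)}\lesssim\|Pu\|_\Omega+\|u\|_\Omega$ for all $u\in H^m(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $n\times n$ minors of $P(\zeta)$ have no common zero except $0$. By the Nullstellensatz, they generate an ideal which contains every monomial $\zeta^\sigma$ of some degree $m+k_0$. Cramer's rule yields $\zeta^\sigma I_n=Q_\sigma(\zeta)P(\zeta)$ with a polynomial matrix $Q_\sigma$, which we may replace by its homogeneous part of degree $k_0$. This is (i). Hence $\|\nabla^{m+k_0}u\|_{H^{-k_0}(\Omega)}\lesssim\|Pu\|_\Omega$, and (ii) follows from Ne\v cas' inequality for negative norms \cite{Nec66}.
\end{proof}

\begin{remark}\label{rem:hyp}\leavevmode
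\begin{enumerate}[(i)]
\item Every non-negative symmetric form $\la A\nabla^mu,\nabla^mv\ra_\Omega$ with constant $A$ is of the type $\la Pu,Pv\ra_\Omega$, since testing with polynomials shows $A\ge0$. Hermitian forms are covered by separating real and imaginary parts.
\item For such forms, Hypothesis~\ref{hyp} is also necessary for Lemma~\ref{lem:AS}~(ii) and for Theorem~\ref{thm:L2}. If $P(\zeta)b=0$ with $\zeta,b\ne0$, then $\ker P$ contains the real and imaginary parts of $(\zeta\cdot x)^kb$ for all $k$. Each of the two statements, however, forces $\ker P\cap H^m(\Omega)$ to be finite-dimensional, by compactness.
\item Examples are $P=\nabla^m$, $P=(\partial_1^m,\dots,\partial_d^m)$ and $Pu=\nabla^{m-1}(\nabla u+\nabla u^T)$, each followed by any injective matrix. The plate form with density $(1-\sigma)|\nabla^2u|^2+\sigma|\Delta u|^2$ is covered exactly for $-\frac1{d-1}\le\sigma<1$, the range of \cite{Ver05}. The form in \cite{DKP21} belongs to the non-coercive value $\sigma=1$ and lives on a smaller domain.
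\end{enumerate}
\end{remark}

It is convenient to measure interior and boundary data by a single quantity.

\begin{definition}
For $1<p<\infty$, with conjugate exponent $p'$, and $u\in W^{m,1}(\Omega)$, let
\begin{align*}
\tn{v}_{p'}&=\|v\|_{W^{m-1,p'}(\Omega)}+\|\nabla^{m-1}v\|_{\Gamma,p'},\\
[u]_p&=\sup\big\{|\fb(u,v)|\;\big|\;v\in C_c^\infty(\R^d),\ \tn v_{p'}\le1\big\}.
\end{align*}
The index is omitted if $p=2$.
\end{definition}

The trace theorem gives $\|\Tr v\|_{\Gamma,p'}\lesssim\tn v_{p'}$, so \eqref{N2} implies $[u]_p\lesssim\|g\|_{\Gamma,p}$. If $[u]_p<\infty$, then by the Hahn--Banach theorem
\begin{equation}\label{HB}
\fb(u,v)=\la g,\nabla^{m-1}v\ra_\Gamma+\sum_{k<m}\la f_k,\nabla^kv\ra_\Omega ,
\end{equation}
where the $L^p$-norms of $g$ and $f_k$ are $\lesssim[u]_p$. One integration by parts shows
\begin{equation}\label{ibp}
|\la w,\partial^\alpha v\ra_\Omega|\lesssim\|w\|_{H^1(\Omega)}\tn v\qquad(|\alpha|=m).
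\end{equation}
In particular, $[z]\lesssim\|z\|_{H^{m+1}(\Omega)}$. For $\eta\in C_c^\infty(\R^d)$, the commutator $[P,\eta]$ has order $m-1$, and \eqref{ibp} yields
\begin{equation}\label{comm}
|\fb(\eta u,v)-\fb(u,\eta v)|=\big|\la[P,\eta]u,Pv\ra_\Omega-\la Pu,[P,\eta]v\ra_\Omega\big|\lesssim\|u\|_{H^m(\Omega)}\tn v .
\end{equation}
Finally, every $f\in H^{1-m}(\Omega)$ has a \emph{volume potential} $z$ with $Bz=f$ and $\|z\|_{H^{m+1}(\Omega)}\lesssim\|f\|_{H^{1-m}(\Omega)}$. It is obtained by convolving a compactly supported extension of $f$ with a fundamental solution of $B$.

\subsection{Maximal functions and Cauchy data}

We write $\Delta(y,r)=\Gamma\cap B(y,r)$, and $\mathcal M$ for the Hardy--Littlewood operator on $\Gamma$. The letter $K$ denotes a dilation factor which depends on the Lipschitz character and may grow from one occurrence to the next. For a fixed large aperture $A$ and $y\in\Gamma$, let
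\[
w^*(y)=\sup_{x\in\Omega,\ |x-y|<A\rho(x)}|w(x)|,\qquad
w^\sharp(y)=\sup_{x\in\Omega}\Big(\frac{\rho(x)}{|x-y|}\Big)^{d-1}\fint_{B(x,\rho(x)/2)}|w| .
\]
If $\hat x\in\Gamma$ is closest to $x$, then $|w|\le\inf_{\Delta(\hat x,\rho(x))}w^*$ on $B(x,\rho(x)/2)$. Hence $w^\sharp\lesssim\mathcal M(w^*)$. Conversely, interior estimates give $w^*\lesssim w^\sharp$ if $w=\nabla^ku$ and $Bu=0$. For such $w$, the two maximal functions therefore have comparable $L^p$-norms, $1<p<\infty$.

Let $w_r^\sharp(y)$ be the second supremum restricted to $|x-y|<r$. In a coordinate cylinder in which $\Omega$ lies above a graph, let $V_rw(y)=\operatorname{ess\,sup}_{0<t<r}|w(y+te_d)|$. The triangle inequality and Fubini's theorem give, for small $r$,
\begin{equation}\label{sharp}
w^\sharp(y)\le w_r^\sharp(y)+3^{d-1}\inf_{\Delta(y,2r)}w^\sharp,\qquad
w_r^\sharp(y)\lesssim\mathcal M\big(1_{\Delta(y,Kr)}V_{Kr}w\big)(y).
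\end{equation}
Using Fubini's theorem in all cylinders and the fundamental theorem of calculus on vertical segments, we likewise obtain
\begin{equation}\label{W1p}
\|w^\sharp\|_{\Gamma,p}\lesssim\|w\|_{W^{1,p}(\Omega)}\qquad(1<p<\infty).
\end{equation}

The next lemma collects the known results on which the $L^2$-theory rests.

\begin{lemma}\label{lem:known}\leavevmode
\begin{enumerate}[\upshape(i)]
\item If $E\in C^\infty(\R^d\setminus\{0\})$ is odd and homogeneous of degree $1-d$, then $\|(E*(h\,dS))^*\|_{\Gamma,p}\lesssim\|h\|_{\Gamma,p}$ for $1<p<\infty$, with a constant that also depends on $E$.
\item If $u\in H^m(\Omega)$ and $Bu=0$, then
\[
X(u):=\|u\|_{H^m(\Omega)}+\|\rho^{1/2}\nabla^{m+1}u\|_\Omega\approx\|u\|_{H^m(\Omega)}+\|(\nabla^mu)^*\|_\Gamma\approx\|u\|_{H^{m+1/2}(\Omega)} .
\]
\item There are smooth domains $\Omega_j\Subset\Omega$ which increase to $\Omega$ and have uniformly bounded Lipschitz character, such that their boundaries satisfy $\int_{\Gamma_j}\phi\to\int_\Gamma\phi$ for $\phi\in C(\R^d)$ and $\int_{\Gamma_j}|w|\lesssim\int_\Gamma w^*$ for $w\in C(\Omega)$.
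\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the theorem of Coifman, McIntosh and Meyer \cite{CMM82}; for this formulation see \cite[Section~3]{HMT10}. The first equivalence in (ii) is the area integral estimate of Dahlberg, Kenig, Pipher and Verchota \cite{DKPV97} for real symmetric elliptic systems, applied to $\nabla u$. The second is \cite[Theorem~4.1]{JK95}, where harmonicity enters only through interior estimates. For (iii), see \cite[Theorem~1.12]{Ver84}.
\end{proof}

Let $\tau_{ij}=\nu_i\partial_j-\nu_j\partial_i$ and $\tau=(\tau_{ij})$. For $\psi\in W^{1,1}(\Omega)$ and $h\in C_c^\infty(\R^d)$, the weak tangential derivatives are defined by
\begin{equation}\label{tang}
\la\tau_{ij}\psi,h\ra_\Gamma:=-\la\psi,\tau_{ij}h\ra_\Gamma=\int_\Omega\partial_j\psi\cdot\partial_ih-\partial_i\psi\cdot\partial_jh .
\end{equation}
If $\psi$ is smooth in $\Omega$, exhausting the last integral with Lemma~\ref{lem:known}~(iii) shows $\|\tau\psi\|_{\Gamma,p}\lesssim\|(\nabla\psi)^*\|_{\Gamma,p}$. We now record that the Dirichlet and Neumann data together control a solution. This is a version of Green's representation formula.

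\begin{lemma}\label{lem:cauchy}
Let $1<p<\infty$ and $u\in W^{m,1}(\Omega)$.
\begin{enumerate}[\upshape(i)]
\item We have $\|(\nabla^mu)^\sharp\|_{\Gamma,p}\lesssim[u]_p+\|\tau\nabla^{m-1}u\|_{\Gamma,p}$.
\item If $\fb(u,v)=\la H,\nabla^mv\ra_\Gamma$ for all $v\in C_c^\infty(\R^d)$, then $\|(\nabla^{m-1}u)^\sharp\|_{\Gamma,p}\lesssim\|H\|_{\Gamma,p}+\|\nabla^{m-1}u\|_{\Gamma,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Pu=\mathbf P\nabla^mu$ with a constant matrix $\mathbf P$. Let $w=1_\Omega\nabla^mu$, and regard $\ell=\fb(u,\cdot)$ as a distribution on $\R^d$. Then $\hat\ell=(-i)^mP(\xi)^T\mathbf P\hat w$ and $\widehat{\curl w}=i\xi\wedge\hat w$, where $\curl$ and $\wedge$ act on the first tensor index.

Let $\xi\in\R^d\setminus\{0\}$. A symmetric tensor $W$ with $\xi\wedge W=0$ has the form $\xi^{\otimes m}\otimes b$, and then $P(\xi)^T\mathbf PW=P(\xi)^TP(\xi)b$. So $W\mapsto(\xi\wedge W,P(\xi)^T\mathbf PW)$ is injective. Its Moore--Penrose inverse on the unit sphere, extended by homogeneity, gives
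\begin{equation}\label{hodge}
\hat w=M_1\,\widehat{\curl w}+M_m\,\hat\ell\qquad(\xi\ne0),
\end{equation}
with smooth matrices satisfying $M_k(t\xi)=t^{-k}M_k(\xi)$ for all real $t\neq0$.

(i) Denote the right-hand side by $D$. By \eqref{tang}, $\curl w=-(\tau\nabla^{m-1}u)\,dS$. Insert this and \eqref{HB} into \eqref{hodge}. The two boundary densities are multiplied by odd symbols of degree $-1$, so they contribute potentials as in Lemma~\ref{lem:known}~(i). Let $w'$ be the remainder. At high frequencies, $w'$ arises from the functions $1_\Omega f_k$ through symbols of order at most $-1$. Since $\ell$ annihilates polynomials of degree less than $m$, we have $|\hat\ell(\xi)|\lesssim|\xi|^mD$, and therefore $|\hat w'(\xi)|\lesssim|\xi|^{-1}D$, for $|\xi|\le2$. With Mikhlin's theorem we get $\|w'\|_{W^{1,p}(\Omega)}\lesssim D$, and \eqref{W1p} completes the proof.

(ii) Let $w_0=1_\Omega\nabla^{m-1}u$ and $\mu=\nu\otimes\nabla^{m-1}u\,dS$. Then $\nabla w_0=w-\mu$, so $\curl w=\curl\mu$. Also, $\ell=(-1)^m\Div^m(H\,dS)$. By \eqref{hodge}, the function $\hat w_0=-i|\xi|^{-2}\xi\cdot(\hat w-\hat\mu)$ arises from $\hat\mu$ and $\widehat{H\,dS}$ through odd symbols of degree $-1$. Now apply Lemma~\ref{lem:known}~(i).
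\end{proof}

\section{Identification of the co-normal trace}\label{sec:L2}

\subsection{Conjugate solutions}

In this subsection, $u\in C^\infty(\overline\Omega)$ solves $Bu=0$. Choose Cartesian coordinates $x=(x',x_d)$ and a cylinder $Z=\{|x'|<2r_0,\ |x_d|<2h_0\}$ in which $\Omega$ is given by $x_d>\varphi(x')$, with $|\varphi|<h_0$. Let $Z'=\frac12\overline Z$. Rotations affect neither Hypothesis~\ref{hyp} nor Lemma~\ref{lem:AS}. We have $\nu_d\le-c<0$ on $\Gamma\cap Z'$, and $\rho\approx x_d-\varphi(x')$ on $\Omega\cap Z'$.

For $w\in C^\infty(\overline\Omega)$ with support in $Z'$, put
\[
Iw(x)=-\int_{x_d}^{2h_0}w(x',t)\,dt\quad(x\in\overline\Omega\cap Z),\qquad R_jw=\partial_jIw\quad(j<d).
\]
Extended by zero, $Iw$ again belongs to $C^\infty(\overline\Omega)$ and has support in $Z'$. The operator $I$ inverts $\partial_d$ and commutes with all derivatives. Hardy's inequality on vertical lines gives
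\begin{equation}\label{hardy}
\|\rho^aIw\|_\Omega\lesssim\|\rho^{a+1}w\|_\Omega\qquad(a\ge0).
\end{equation}
Fix a smooth cut-off function $\eta$ with support in $Z'$, and define
\[
u_\kappa=R_1^{\kappa_1}\cdots R_{d-1}^{\kappa_{d-1}}(\eta u)\qquad(\kappa\in\N_0^{d-1}).
\]
Thus $u_0=\eta u$, and
\begin{equation}\label{CR}
\partial_ju_\kappa=\partial_du_{\kappa+e_j}\qquad(j<d).
\end{equation}

\begin{lemma}\label{lem:conj}
For every $\kappa$, we have $\|u_\kappa\|_{H^m(\Omega)}+\|\nabla^mu_\kappa\|_\Gamma\lesssim X(u)$. Moreover, $\|I^mBu_0\|_{H^1(\Omega)}\lesssim X(u)$.
\end{lemma}

\begin{proof}
Interior estimates give
\begin{equation}\label{weights}
\|\rho^a\nabla^ku\|_\Omega\lesssim X(u)\qquad\text{whenever }a\ge\max\{0,k-m-\tfrac12\}.
\end{equation}
By Leibniz' rule, \eqref{weights} also holds with $u_0$ in place of $u$ on the left. It then holds for $u_\kappa$, because $\|\rho^a\nabla^ku_\kappa\|_\Omega\lesssim\|\rho^{a+|\kappa|}\nabla^{k+|\kappa|}u_0\|_\Omega$ by \eqref{hardy}. In particular, $X(u_\kappa)\lesssim X(u)$.

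The function $Bu_0=[B,\eta]u$ involves at most $2m-1$ derivatives of $u$. So \eqref{weights} gives $\|\rho^{m-1+k}\nabla^kBu_0\|_\Omega\lesssim X(u)$ for all $k\ge0$. Together with \eqref{hardy}, this proves the last assertion, and it shows $\|\rho^{m-1}Bu_\kappa\|_\Omega\lesssim X(u)$. By Hardy's inequality in $H_0^{m-1}(\Omega)$, we obtain $\|Bu_\kappa\|_{H^{1-m}(\Omega)}\lesssim X(u)$.

Let $z$ be a volume potential of $Bu_\kappa$. Then $B(u_\kappa-z)=0$, and Lemma~\ref{lem:known}~(ii) yields
\[
\|\nabla^mu_\kappa\|_\Gamma\le\|(\nabla^m(u_\kappa-z))^*\|_\Gamma+\|\nabla^mz\|_\Gamma\lesssim X(u_\kappa)+\|z\|_{H^{m+1}(\Omega)}\lesssim X(u).\qedhere
\]
\end{proof}

We come to the central estimate.

\begin{proposition}\label{prop:apriori}
Let $u\in C^\infty(\overline\Omega)$ and $Bu=0$. Then
\begin{enumerate}[\upshape(i)]
\item $[u]\lesssim X(u)$,
\item $X(u)\lesssim[u]+\|u\|_{H^m(\Omega)}$.
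\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $\chi\in C_c^\infty(\Omega)$ we have $[\chi u]\lesssim\|\chi u\|_{H^{m+1}(\Omega)}\lesssim X(u)$. By a partition of unity, it remains to estimate $[u_0]$. For $w$ supported in $Z'$, smooth $\phi$ and $j<d$, the divergence theorem gives
\[
\la w,\partial_j\phi\ra_\Omega=\la R_jw,\partial_d\phi\ra_\Omega+\la\nu_jw-\nu_dR_jw,\phi\ra_\Gamma .
\]
We use this repeatedly in $\fb(u_0,v)=\sum_\alpha\la P_\alpha^TPu_0,\partial^\alpha v\ra_\Omega$, until all derivatives on $v$ are vertical. Each boundary term pairs some $Pu_\kappa$, $|\kappa|\le m$, with $\nabla^{m-1}v$. The remaining interior term is
\[
\sum_\alpha\la\partial^\alpha I^mP_\alpha^TPu_0,\partial_d^mv\ra_\Omega=(-1)^m\la I^mBu_0,\partial_d^mv\ra_\Omega .
\]
By Lemma~\ref{lem:conj} and \eqref{ibp}, all these terms are $\lesssim X(u)\tn v$.

(ii) Normalize $X(u)=1$ and put $\delta=[u]+\|u\|_{H^m(\Omega)}$. Then $\delta\lesssim1$ by (i), and we must show $\delta\gtrsim1$. Consider the numbers
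\[
s(\kappa,\lambda)=\fb(u_\kappa,\partial_du_\lambda)\qquad(\kappa,\lambda\in\N_0^{d-1}).
\]
Integrate $\partial_d(Pu_\kappa\cdot Pu_\lambda)$ and $\partial_j(Pu_\kappa\cdot Pu_\lambda)$ over $\Omega$. In view of \eqref{CR}, this gives
\begin{align}
s(\kappa,\lambda)+s(\lambda,\kappa)&=\int_\Gamma\nu_d\,Pu_\kappa\cdot Pu_\lambda\,dS,\label{R1}\\
s(\kappa,\lambda+e_j)+s(\lambda,\kappa+e_j)&=\int_\Gamma\nu_j\,Pu_\kappa\cdot Pu_\lambda\,dS\qquad(j<d).\label{R2}
\end{align}
By Lemma~\ref{lem:conj}, both right-hand sides are $\lesssim\|Pu_\kappa\|_\Gamma$ in modulus. For $\lambda=\kappa$, Equation~\eqref{R1} is Rellich's identity, and it yields
\begin{equation}\label{R3}
\|Pu_\kappa\|_\Gamma^2\lesssim|s(\kappa,\kappa)| .
\end{equation}
We claim that, with constants depending on $\kappa$ and $\lambda$,
\begin{equation}\label{claim}
|s(\kappa,\lambda)|\lesssim\delta^{4^{-|\kappa|}}\qquad\text{for all }\kappa,\lambda .
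\end{equation}
We use induction on $|\kappa|$. We have $[u_0]\lesssim\delta$ by \eqref{comm}, and $\tn{\partial_du_\lambda}\lesssim1$ by Lemma~\ref{lem:conj}. This settles the case $\kappa=0$.

Assume \eqref{claim} for some $\kappa$ and all $\lambda$. Put $t=\delta^{4^{-|\kappa|}}$ and $\kappa'=\kappa+e_j$. By \eqref{R3}, $\|Pu_\kappa\|_\Gamma\lesssim t^{1/2}$. Hence \eqref{R2} shows
\begin{equation}\label{half}
|s(\lambda,\kappa')|\lesssim t^{1/2}\qquad\text{for all }\lambda .
\end{equation}
Choosing $\lambda=\kappa'$ and using \eqref{R3} again, we find $\|Pu_{\kappa'}\|_\Gamma\lesssim t^{1/4}$. Now \eqref{R1} and \eqref{half} give $|s(\kappa',\lambda)|\lesssim t^{1/4}$ for all $\lambda$. This proves \eqref{claim}.

Consequently, $\|Pu_\kappa\|_\Gamma\lesssim\delta^\theta$ for all $|\kappa|\le k_0$, where $\theta=\frac12 4^{-k_0}$. Apply Lemma~\ref{lem:AS}~(i) to $U=I^{k_0}u_0$. The components of $\nabla^{k_0}PU$ are precisely the functions $Pu_\kappa$ with $|\kappa|\le k_0$, while $\nabla^mu_0=\nabla^m\partial_d^{k_0}U$ is a part of $\nabla^{m+k_0}U$. Thus $\|\nabla^mu_0\|_\Gamma\lesssim\delta^\theta$. Summing over a partition of unity near $\Gamma$, we get $\|\nabla^mu\|_\Gamma\lesssim\delta^\theta$. Finally, Lemma~\ref{lem:known}~(ii) and Lemma~\ref{lem:cauchy}~(i) yield
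\[
1=X(u)\lesssim\|u\|_{H^m(\Omega)}+[u]+\|\nabla^mu\|_\Gamma\lesssim\delta^\theta.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:square}
The bound for $Pu$ on $\Gamma$ alone would not suffice. Let $\Omega=(0,1)^2$ and $P=(\partial_1^3,\partial_2^3)$. The function $\phi(t)=e^{-t/2}\sin(\sqrt3\,t/2)$ satisfies $\phi'''=\phi$, $\phi(0)=0$ and $\phi'(0)\ne0$. Hence $u^{(k)}(x)=k^{-3}\cos(kx_1)\phi(kx_2)$ solves $Bu^{(k)}=0$, and $Pu^{(k)}$ vanishes on $\{x_2=0\}$. As $k\to\infty$, we have $\|Pu^{(k)}\|_\Gamma+\|u^{(k)}\|_{H^3(\Omega)}\to0$, whereas $\|\nabla^3u^{(k)}\|_\Gamma$ stays away from zero.
\end{remark}

\subsection{Regularity of weak solutions}

\begin{theorem}\label{thm:L2}
Assume Hypothesis~\ref{hyp}, and let $u\in H^m(\Omega)$. Then $[u]<\infty$ if and only if $u\in H^{m+1/2}(\Omega)$ and $Bu\in H^{1-m}(\Omega)$. In this case,
\[
\|(\nabla^mu)^\sharp\|_\Gamma\lesssim\|u\|_{H^{m+1/2}(\Omega)}+\|Bu\|_{H^{1-m}(\Omega)}\approx[u]+\|u\|_\Omega .
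\]
\end{theorem}

\begin{proof}
Let $[u]<\infty$. Testing with $C_c^\infty(\Omega)$ gives $\|Bu\|_{H^{1-m}(\Omega)}\lesssim[u]$. By \eqref{HB},
\begin{equation}\label{shift}
\fb(u,v)+\la u,v\ra_\Omega=\la g,\nabla^{m-1}v\ra_\Gamma+\sum_{k<m}\la f_k,\nabla^kv\ra_\Omega\qquad(v\in H^m(\Omega)),
\end{equation}
where $D:=\|g\|_\Gamma+\sum_k\|f_k\|_\Omega\lesssim[u]+\|u\|_\Omega$. By Lemma~\ref{lem:AS}~(ii), problem \eqref{shift} is uniquely solvable for all square integrable data, with $\|u\|_{H^m(\Omega)}\lesssim D$. So it suffices to prove $\|u\|_{H^{m+1/2}(\Omega)}\lesssim D$ for the dense class of data $g\in C_c^\infty(\R^d)$, $f_k\in C_c^\infty(\Omega)$.

Let $u_j$ solve \eqref{shift} on the domain $\Omega_j$ from Lemma~\ref{lem:known}~(iii). The corresponding norms of the data satisfy $D_j\to D$, and on $\Omega_j$ we have $[u_j]+\|u_j\|_{H^m(\Omega_j)}\lesssim D_j$. The regularity theory for coercive problems in smooth domains gives $u_j\in C^\infty(\overline{\Omega_j})$. The function $Bu_j=\sum_k(-1)^k\Div^kf_k-u_j$ has a smooth extension to $\R^d$, supported in a fixed ball, whose $H^{1-m}$-norm is $\lesssim D_j$. It therefore has a smooth volume potential $z_j$ with $\|z_j\|_{H^{m+1}(\Omega_j)}\lesssim D_j$. Applying Proposition~\ref{prop:apriori}~(ii) and Lemma~\ref{lem:known}~(ii) to $u_j-z_j$, we obtain
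\[
\|u_j\|_{H^{m+1/2}(\Omega_j)}\lesssim D_j,
\]
uniformly in $j$. Along a subsequence, the functions $1_{\Omega_j}\nabla^ku_j$, $k\le m$, converge weakly in $L^2(\Omega)$ to the derivatives of an element of $H^m(\Omega)$. This element satisfies \eqref{shift} for all smooth $v$, so it equals $u$. Weak lower semicontinuity on each $\Omega_i$ and monotone convergence give $\|u\|_{H^{m+1/2}(\Omega)}\lesssim D$.

Conversely, let $Y:=\|u\|_{H^{m+1/2}(\Omega)}+\|Bu\|_{H^{1-m}(\Omega)}<\infty$. Write $u=z+u'$, where $z$ is a volume potential of $Bu$. Then $Bu'=0$ and $X(u')\lesssim Y$. The bound for $(\nabla^mu)^\sharp$ follows from \eqref{W1p} and Lemma~\ref{lem:known}~(ii). Furthermore, $u'$ is smooth on $\overline{\Omega_j}$, and $X(u')$ does not increase when $\Omega$ is replaced by $\Omega_j$. Apply Proposition~\ref{prop:apriori}~(i) on $\Omega_j$, and let $j\to\infty$ for a fixed test function. This shows $[u']\lesssim Y$. Since also $[z]\lesssim Y$, the proof is complete.
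\end{proof}

Let $H^s_B(\Omega)=\{u\in H^s(\Omega)\mid Bu\in L^2(\Omega)\}$, with the graph norm. We define the weak co-normal trace through Green's formula, in analogy with \cite[Section~2]{Plo24}.

\begin{definition}
Let $W$ be the closure of $\Tr H^m(\Omega)$ in $L^2(\Gamma)$. We say that $u\in H_B^m(\Omega)$ belongs to $D(\NN)$, with $\NN u=g$, if $g\in W$ and
\[
\fb(u,v)-\la Bu,v\ra_\Omega=\la g,\Tr v\ra_\Gamma\qquad(v\in H^m(\Omega)).
\]
\end{definition}

\begin{corollary}\label{cor:trace}
We have $D(\NN)=H_B^{m+1/2}(\Omega)$, and $\NN\colon H_B^{m+1/2}(\Omega)\to W$ is bounded and surjective.
\end{corollary}

\begin{proof}
Every $u\in D(\NN)$ satisfies $[u]<\infty$, so $u\in H_B^{m+1/2}(\Omega)$. Conversely, let $\|u\|_{H_B^{m+1/2}(\Omega)}\le1$. By Theorem~\ref{thm:L2} and \eqref{HB},
\[
\fb(u,v)-\la Bu,v\ra_\Omega=\la g,\nabla^{m-1}v\ra_\Gamma+\ell_0(v),
\]
where $\|g\|_\Gamma\lesssim1$, and $\ell_0$ is a functional of norm $\lesssim1$ on $H^{m-1}(\Omega)$ which vanishes on test functions. If $m=1$, then $\ell_0=0$. If $m\ge2$, the higher-order trace theorem on Lipschitz domains \cite{MMS10} gives
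\[
|\ell_0(v)|\lesssim\dist_{H^{m-1}(\Omega)}\big(v,H_0^{m-1}(\Omega)\big)\lesssim\sum_{k\le m-2}\|\nabla^kv\|_{H^{1/2}(\Gamma)}\lesssim\|\Tr v\|_\Gamma .
\]
The last step uses $H^1(\Gamma)\subset H^{1/2}(\Gamma)$. By Riesz' theorem, $u\in D(\NN)$ and $\|\NN u\|_\Gamma\lesssim1$. For surjectivity, solve $\fb(u,v)+\la u,v\ra_\Omega=\la g,\Tr v\ra_\Gamma$.
\end{proof}

\section{Extension to the $L^p$-scale}\label{sec:Lp}

From now on, constants may depend on $\Omega$. We call $g\in L^p(\Gamma)$ \emph{compatible} if $\la g,\Tr\pi\ra_\Gamma=0$ for all $\pi\in\ker P$. This is necessary for \eqref{N2}. By Lemma~\ref{lem:AS} and compactness, $\fb$ is coercive on $H^m(\Omega)/\ker P$. So for compatible $g\in L^2(\Gamma)$, the Lax--Milgram lemma and Theorem~\ref{thm:L2} provide a solution of \eqref{N1}--\eqref{N3} with
\begin{equation}\label{p2}
\|u\|_{H^m(\Omega)}+\|(\nabla^mu)^\sharp\|_\Gamma\lesssim\|g\|_\Gamma .
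\end{equation}

To reach other exponents, we follow the scheme of \cite{She07}. For a surface ball $\Delta$, write $\la F\ra_{q,\Delta}=(\fint_\Delta|F|^q)^{1/q}$. We use two real-variable results for functions $F,G\ge0$ on $\Gamma$.

\begin{enumerate}
\item[(G)] (Gehring's lemma \cite[Chapter~V]{Gia83}.) Let $1\le s<q$. Suppose that $\la F\ra_{q,\Delta}\lesssim\la F\ra_{s,K\Delta}+\la G\ra_{q,K\Delta}<\infty$ for all small $\Delta$ such that $K\Delta$ lies in a given open subset of $\Gamma$. Then the same holds, with larger constants, for all exponents in some interval $[q,q+\eps]$.
\item[(S)] (Shen \cite[Section~3]{She07}.) Let $2<q<q_1$ and $F\in L^2(\Gamma)$. Suppose that for each small $\Delta$ we have $F\le F_1+F_2$ on $2\Delta$, where
\[
\la F_1\ra_{2,2\Delta}\lesssim\la G\ra_{2,K\Delta},\qquad\la F_2\ra_{q_1,2\Delta}\lesssim\la F\ra_{2,K\Delta}+\la G\ra_{2,K\Delta}.
\]
Then $\|F\|_{\Gamma,q}\lesssim\|F\|_\Gamma+\|G\|_{\Gamma,q}$.
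\end{enumerate}

\subsection{Local estimates}

Let $y\in\Gamma$. In graph coordinates centered at $y$, put
\[
D_r=D(y,r)=\{|x'|<r,\ \varphi(x')<x_d<10(1+\operatorname{Lip}\varphi)r\}.
\]
For small $r$, the domains $r^{-1}D_r$ have uniformly bounded Lipschitz character. Let $q_*=\frac{2(d-1)}{d-3}$ if $d\ge4$. If $d\le3$, let $q_*\in(2,\infty)$ be arbitrary.

\begin{lemma}\label{lem:local}
Let $u\in H^m(\Omega)$ satisfy \eqref{N2} with $g\in L^2(\Gamma)$, and let $\Delta=\Delta(y,r)$ be small.
\begin{enumerate}[\upshape(i)]
\item For every constant symmetric tensor $c$,
\[
\la(\nabla^mu)_r^\sharp\ra_{2,\Delta}^2+\fint_{D_r}|\nabla^mu|^2\lesssim\frac1{r^2}\fint_{D_{8r}}|\nabla^{m-1}u-c|^2+\la g\ra_{2,K\Delta}^2 .
\]
\item With $s=\frac{2d}{d+2}$, we have $\la(\nabla^mu)^\sharp\ra_{2,\Delta}\lesssim\la(\nabla^mu)^\sharp\ra_{s,K\Delta}+\la g\ra_{2,K\Delta}$.
\item We have $\la(\nabla^{m-1}u)^\sharp\ra_{q_*,\Delta}\lesssim\la(\nabla^{m-1}u)^\sharp\ra_{2,K\Delta}+\la g\ra_{2,K\Delta}$.
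\end{enumerate}
\end{lemma}

\begin{proof}
(i) Replace $u$ by $r^{-m}u(r\,\cdot)$. The component $g_k$ of the data becomes $r^{m-1-k}g_k(r\,\cdot)$, and $r^{m-1-k}\le1$. So we may take $r=1$. Subtracting a polynomial of degree less than $m$, we may assume that $c=0$ and $\|u\|_{H^{m-1}(D_8)}\lesssim\|\nabla^{m-1}u\|_{D_8}$. Let $Y^2$ be the right-hand side of (i).

Choose a cut-off function $\chi$ which equals $1$ on $D_6$ and vanishes near the top and the sides of $D_8$. Testing with $\chi^{2m}u$ gives
\[
\|\chi^mPu\|_{D_8}^2\lesssim Y\big(\|\chi^mPu\|_{D_8}+\|\chi^mu\|_{H^m(D_8)}\big).
\]
By Lemma~\ref{lem:AS}~(ii), $\|\chi^mu\|_{H^m(D_8)}\lesssim\|\chi^mPu\|_{D_8}+Y$. Hence $\|u\|_{H^m(D_6)}\lesssim Y$.

Next, let $\eta$ equal $1$ on $D_5$ and vanish near the top and the sides of $D_6$. On the domain $D_6$ we have $[\eta u]\lesssim Y$, by \eqref{comm}. Theorem~\ref{thm:L2} on $D_6$ now bounds the maximal function.

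(ii) For $w=\nabla^ku$ we have $|w(z+te_d)|\lesssim w^\sharp(z)$, and therefore
\begin{equation}\label{solid}
\fint_{D_r}|w|^q\lesssim\la w^\sharp\ra_{q,K\Delta}^q\qquad(q\ge1).
\end{equation}
Combine the first inequality in \eqref{sharp} with (i), the Sobolev--Poincar\'e inequality on $D_{8r}$, and \eqref{solid}.

(iii) Let $w=\nabla^{m-1}u$. By \eqref{sharp} and the maximal theorem, it suffices to estimate $V_Rw$ on $\Delta(y,R)$, where $R$ is a fixed multiple of $r$. For $z$ in this ball, interior estimates give
\begin{align*}
V_Rw(z)&\le|w(z+Re_d)|+\int_0^R|\nabla^mu(z+te_d)|\,dt\\
&\lesssim\inf_\Delta w^\sharp+\int_0^R\fint_{\Delta(z,t)}(\nabla^mu)^\sharp_{2R}\,dS\,dt .
\end{align*}
The last term is a truncated fractional integral of order one on $\Gamma$. Its $L^{q_*}$-average is thus $\lesssim R\,\la(\nabla^mu)^\sharp_{2R}\ra_{2,\Delta(y,2R)}$. We conclude with (i), for $c=0$, and \eqref{solid}.
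\end{proof}

\subsection{The dual problem}

The space $\mathcal E=\{\tau\nabla^{m-1}\pi\mid\pi\in\ker P\}\subset L^\infty(\Gamma)$ is finite-dimensional. Fix a basis $(b_i)$ of $\mathcal E$ and fields $h^i\in C_c^\infty(\R^d)$ with $\la h^i,b_j\ra_\Gamma=\delta_{ij}$. For a field $h\in C_c^\infty(\R^d)$ of the same tensor type, put
\[
\tilde h=h-\sum_i\la h,b_i\ra_\Gamma h^i,\qquad g_h=\Big(0,\dots,0,-\sum_{j,k}\tau_{jk}\tilde h_{jk}\Big)\in L^\infty(\Gamma).
\]
Then $\la g_h,\Tr\phi\ra_\Gamma=\la\tilde h,\tau\nabla^{m-1}\phi\ra_\Gamma$ for all $\phi\in W^{m,1}(\Omega)$, so $g_h$ is compatible. Let $v_h\in H^m(\Omega)$ be the solution of \eqref{N2} with data $g_h$ for which $\Tr v_h$ is compatible. It is unique, and linear in $h$, because $\Tr$ is injective on $\ker P$. Indeed, if $\pi\in\ker P$ and $\Tr\pi=0$, then $P(1_\Omega\pi)=0$ on $\R^d$, so $1_\Omega\pi$ is a polynomial.

\begin{lemma}\label{lem:dual}
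There is $q_1>q_*$ such that, for $2\le q<q_1$,
\[
\|\Tr v_h\|_{\Gamma,q}+\|(\nabla^{m-1}v_h)^\sharp\|_{\Gamma,q}\lesssim\|h\|_{\Gamma,q}.
\]
\end{lemma}

\begin{proof}
Let $u$ be the solution from \eqref{p2} with data $\Tr v_h$. Then
\[
\|\Tr v_h\|_\Gamma^2=\fb(u,v_h)=\la\tilde h,\tau\nabla^{m-1}u\ra_\Gamma\lesssim\|h\|_\Gamma\|\Tr v_h\|_\Gamma .
\]
Together with Lemma~\ref{lem:cauchy}~(ii), this proves the case $q=2$.

For $q>2$, we apply (S) to $F=(\nabla^{m-1}v_h)^\sharp$ and $G=|h|+\|h\|_{\Gamma,1}$. Given $\Delta=\Delta(y,r)$, take a smooth $0\le\chi\le1$ which equals $1$ on $B(y,Kr)$ and is supported in $B(y,2Kr)$, with $K$ large. Let
\[
F_1=(\nabla^{m-1}v_{\chi h})^\sharp,\qquad F_2=(\nabla^{m-1}v_{(1-\chi)h})^\sharp .
\]
The case $q=2$ gives $\|F_1\|_\Gamma\lesssim\|\chi h\|_\Gamma$, which is the required bound for $F_1$. On $K\Delta$ we have $|g_{(1-\chi)h}|\lesssim\|h\|_{\Gamma,1}$. So Lemma~\ref{lem:local}~(iii) and (G) provide $q_1>q_*$, independent of $h$ and $\Delta$, with
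\[
\la F_2\ra_{q_1,2\Delta}\lesssim\la F_2\ra_{2,K\Delta}+\|h\|_{\Gamma,1}.
\]
As $F_2\le F+F_1$, this is the required bound for $F_2$. Hence $\|F\|_{\Gamma,q}\lesssim\|h\|_{\Gamma,q}$. Finally, $|\nabla^{m-1}v_h|\lesssim F$ on $\Gamma$. The lower components of $\Tr v_h$ are then controlled by Poincar\'e's inequality on $\Gamma$ and the case $q=2$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm:Lp}
Assume Hypothesis~\ref{hyp}. There is $\eps>0$, depending on $\Omega$ and $P$, such that the following holds for every $p$ in the range \eqref{range}.
\begin{enumerate}[\upshape(i)]
\item For every compatible $g\in L^p(\Gamma)$, problem \eqref{N1}--\eqref{N3} has a solution with $\|(\nabla^mu)^*\|_{\Gamma,p}\lesssim\|g\|_{\Gamma,p}$.
\item Any two solutions of \eqref{N1}--\eqref{N3} differ by an element of $\ker P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Note that \eqref{N3} implies $u\in W^{m,p}(\Omega)$. For $2\le p<2+\eps$, part (i) follows from \eqref{p2}, Lemma~\ref{lem:local}~(ii) and (G). Part (ii) follows by testing the difference of two solutions with itself.

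Now let $p<2$. If $d\ge4$, then $q_*'=\frac{2(d-1)}{d+1}$, and if $d\le3$, then $q_*$ is at our disposal. So we may assume $2<p'<q_1$. We call $u$ \emph{normalized} if $\la h^i,\tau\nabla^{m-1}u\ra_\Gamma=0$ for all $i$ and $\int_\Omega\nabla^ku=0$ for $k<m$. This can always be achieved by adding an element of $\ker P$. For normalized $u$ we have
\begin{equation}\label{norm}
\la h,\tau\nabla^{m-1}u\ra_\Gamma=\la g_h,\Tr u\ra_\Gamma\qquad\text{for all }h.
\end{equation}

(i) Suppose first that $g\in L^2(\Gamma)$, and let $u\in H^m(\Omega)$ be a normalized solution. By \eqref{norm} and Lemma~\ref{lem:dual},
\[
|\la h,\tau\nabla^{m-1}u\ra_\Gamma|=|\fb(u,v_h)|=|\la g,\Tr v_h\ra_\Gamma|\lesssim\|g\|_{\Gamma,p}\|h\|_{\Gamma,p'} .
\]
Thus $\|\tau\nabla^{m-1}u\|_{\Gamma,p}\lesssim\|g\|_{\Gamma,p}$, and Lemma~\ref{lem:cauchy}~(i) gives the estimate. A general compatible $g$ is the $L^p$-limit of compatible data in $L^2(\Gamma)$. The corresponding normalized solutions converge in $W^{m,p}(\Omega)$, and the limit has the required properties.

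(ii) Let $u$ be a normalized solution with $g=0$. Fix $h$ and put $v=v_h$. The integral $\fb(u,v)$ need not converge, so we regularize both functions near $\Gamma$.

For small $t$, choose a maximal $t$-separated set $\{y_i\}\subset\Gamma$ and functions $\psi_i\in C_c^\infty(B(y_i,4t))$ with $|\nabla^k\psi_i|\lesssim t^{-k}$ and $\sum_i\psi_i=1$ on $\{\rho<t\}$. For $w\in\{u,v\}$, let $\pi_i$ be the polynomial of degree less than $m$ such that $\nabla^k(w-\pi_i)$ has mean zero on $D(y_i,20t)$ for all $k<m$. Define
\[
w_t=w-\sum_i\psi_i(w-\pi_i)\in C^\infty(\overline\Omega),\qquad a_i(w)=\fint_{\Omega\cap B(y_i,Kt)}|\nabla^mw| .
\]
By Poincar\'e's inequality, $w_t\to w$ in $W^{m,1}(\Omega)$ as $t\to0$. We also have
\[
w_t-\pi_i=\Big(1-\sum_j\psi_j\Big)(w-\pi_i)+\sum_j\psi_j(\pi_j-\pi_i).
\]
Poincar\'e's inequality and interior estimates on $\{\rho\ge t\}$ therefore give $|\nabla^mw_t|\lesssim a_i(w)$ on $\Omega\cap B(y_i,4t)$. Outside these balls, $w_t=w$. Since $\fb(u,v_t)=0$, it follows that
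\begin{equation}\label{uniq}
|\la g_h,\Tr u_t\ra_\Gamma|=|\fb(u_t,v)-\fb(u,v_t)|\lesssim\sum_it^{d-1}\,a_i(u)\cdot t\,a_i(v).
\end{equation}

We measure sequences in $\ell^q$ with the weight $t^{d-1}$. By \eqref{solid} and \eqref{N3}, the sequence $(a_i(u))$ is bounded in $\ell^p$, uniformly in $t$. Fix $q\in(p',q_1)$. By Lemma~\ref{lem:local}~(i), \eqref{solid} and Lemma~\ref{lem:dual}, the sequence $(t\,a_i(v))$ is uniformly bounded in $\ell^q$. Its norm in $\ell^2$ is $\lesssim t^{1/2}\|v\|_{H^m(\Omega)}$. By H\"older's inequality, it tends to zero in $\ell^{p'}$.

Letting $t\to0$ in \eqref{uniq}, we obtain $\la g_h,\Tr u\ra_\Gamma=0$ for every $h$. By \eqref{norm}, $\tau\nabla^{m-1}u=0$, and Lemma~\ref{lem:cauchy}~(i) yields $\nabla^mu=0$.
\end{proof}

\begin{remark}
For $d\le3$, the range \eqref{range} is $1<p<2+\eps$, which is optimal already for $P=\nabla$ (cf.\ \cite{DK87}). For $d\ge4$, it is the range obtained in \cite{She07} for second-order systems and for the Bi-Laplacian. We make no claim about the optimality of its lower end.
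\end{remark}

\section{Application to Wentzell systems of higher order}\label{sec:W}

Let $\beta,\gamma\in L^\infty(\Gamma,\R)$ with $\operatorname{ess\,inf}\beta>0$. For an operator of order $2m$, the boundary may store energy in the derivatives up to any order $k\le m-1$. For a plate, $k=0$ corresponds to a boundary with mass, and $k=1$ to a boundary with mass and rotational inertia.

Let $\Tr_kv=(v,\dots,\nabla^kv)|_\Gamma$. Let $W_k$ be the closure of $\Tr_kH^m(\Omega)$ in $L^2(\Gamma,\beta^{-1}dS)$, and let $\Pi_k$ be the orthogonal projection onto $W_k$ in this space. We write $\NN_ku=g$ if $u\in H_B^m(\Omega)$, $g\in W_k$ and
\[
\fb(u,v)-\la Bu,v\ra_\Omega=\la g,\Tr_kv\ra_\Gamma\qquad(v\in H^m(\Omega)).
\]
Thus $\NN_{m-1}=\NN$. For $k<m-1$, the existence of $\NN_ku$ includes the static natural boundary conditions. On $\mathcal H=L^2(\Omega)\times W_k$, consider the form
\[
\mathfrak a\big((u,\Tr_ku),(v,\Tr_kv)\big)=\fb(u,v)+\la\beta^{-1}\gamma\Tr_ku,\Tr_kv\ra_\Gamma\qquad(u,v\in H^m(\Omega)).
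\]

\begin{theorem}\label{thm:W}
Assume Hypothesis~\ref{hyp}, and let $0\le k\le m-1$.
\begin{enumerate}[\upshape(i)]
\item The operator $\mathcal A$ associated with $\mathfrak a$ is self-adjoint with compact resolvent, and $-\mathcal A$ generates an analytic semigroup on the complexification of $\mathcal H$.
\item We have
\begin{align*}
D(\mathcal A)&=\{(u,\Tr_ku)\mid u\in H_B^{m+1/2}(\Omega),\ \NN_ku\text{ exists}\},\\
\mathcal A(u,\Tr_ku)&=\big(Bu,\ \Pi_k(\beta\NN_ku+\gamma\Tr_ku)\big).
\end{align*}
The graph norm of $\mathcal A$ controls $\|u\|_{H^{m+1/2}(\Omega)}+\|(\nabla^mu)^\sharp\|_\Gamma$.
\item For $k=m-1$, we have $D(\mathcal A)=\{(u,\Tr u)\mid u\in H_B^{m+1/2}(\Omega)\}$, with equivalent norms.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The form domain contains $C_c^\infty(\Omega)\times\{0\}$, and its second components are dense in $W_k$. So it is dense in $\mathcal H$. The form is symmetric and bounded below by $-\|\gamma\|_\infty$. By Lemma~\ref{lem:AS}~(ii), its norm is equivalent to the norm of $H^m(\Omega)$. Hence the form is closed, and its domain embeds compactly into $\mathcal H$.

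(ii) By definition, $\mathcal A(u,\Tr_ku)=(f_1,f_2)$ means that
\[
\fb(u,v)-\la f_1,v\ra_\Omega=\la\beta^{-1}(f_2-\gamma\Tr_ku),\Tr_kv\ra_\Gamma\qquad(v\in H^m(\Omega)).
\]
This holds if and only if $f_1=Bu$, the trace $\NN_ku$ exists, and $f_2=\Pi_k(\beta\NN_ku+\gamma\Tr_ku)$. The same identity bounds $[u]$ by the graph norm, so Theorem~\ref{thm:L2} applies.

(iii) Combine (ii) with Corollary~\ref{cor:trace}.
\end{proof}

\begin{remark}
For $k=0$ we have $W_0=L^2(\Gamma)$, and $\mathcal H$ is the space used in \cite{DKP21,Plo24}. By analyticity, every orbit $(u(t),\tr u(t))$ lies in $D(\mathcal A^\infty)$ for $t>0$. Hence $u(t)$ and all its time derivatives belong to $H^{m+1/2}(\Omega)$, and $\partial_tu+Bu=0$ holds together with the Wentzell condition $\tr Bu=\beta\NN_0u+\gamma\tr u$ in $L^2(\Gamma)$.
\end{remark}

\end{document}
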